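\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bH}{\mathbb H}
\newcommand{\bU}{\mathbf U}
\newcommand{\HH}{\mathbf H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hS}{\widehat S}
\newcommand{\tX}{\widetilde X}
\newcommand{\tC}{\widetilde C}
\newcommand{\tp}{{\widetilde\wp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
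\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}

\title{Higher $\cL$-invariants for $\GL_3$ over a $p$-adic field\\ and the Drinfeld plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a finite extension of $\Q_p$, and let $\rho$ be the Galois representation of an automorphic form on a definite unitary group in three variables which is Steinberg at a split place with completion $L$. We show that the eigenspace of $\rho$ in the space of $p$-adic automorphic forms contains a finite length locally analytic representation of $\GL_3(L)$ which is built from the local Galois representation alone, and from which the latter can be recovered. There is no condition on $p$, on $L$, on the weights, on the Hodge filtration (which may be critical) or on the reduction of $\rho$. The proof also gives Breuil's $\Ext^1$ conjecture in this case.
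\end{abstract}

\tableofcontents

\section{Introduction and notation}

Let $p$ be a prime, $F^+$ a totally real field and $F$ a CM quadratic extension of $F^+$ in which every place above $p$ splits. Let $\bU$ be a unitary group over $F^+$, compact at infinity and isomorphic to $\GL_3$ over $F$. Choose a place $\wp\mid p$ of $F^+$ and a place $\tp\mid\wp$ of $F$, and put $L:=F_\tp$, so that $\bU(F^+_\wp)\cong\GL_3(L)$. Let $E$ be a large finite extension of $\Q_p$. A level $U^\wp$ away from $\wp$ and an irreducible algebraic representation $W^\wp$ of $\prod_{v\mid p,\,v\ne\wp}\bU(F_v^+)$ define a Banach space $\hS=\hS(U^\wp,W^\wp)$ of $p$-adic automorphic forms \cite[\S6.1]{BD1}. A Galois representation $\rho:\Gal_F\to\GL_3(E)$ defines an ideal $\fm_\rho$ of the Hecke algebra. One expects the $\GL_3(L)$-representation $\hS[\fm_\rho]$ to determine $\rho_\tp:=\rho|_{\Gal_L}$.

Say that $r:\Gal_L\to\GL_3(E)$ is \emph{of Steinberg type} if it is semi-stable, has distinct Hodge--Tate weights at each embedding $\sigma:L\hookrightarrow E$, and $N^2\ne0$ on $D_{\rm st}(r)$. The locally algebraic representation attached to $r$ is then $\St\otimes\Lambda(r)$. Here $\St$ is the smooth Steinberg representation and $\Lambda(r)$ is an unramified twist of an irreducible $\Q_p$-algebraic representation. It does not see the Hodge filtration, that is, the Fontaine--Mazur $\cL$-invariants of $r$. In \S\ref{sec:Pi} we attach to $r$, by a local construction, a locally $\Q_p$-analytic representation $\Pi(r)$ of length $1+10[L:\Q_p]$:
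\[
0\longrightarrow \St\otimes\Lambda(r)\longrightarrow\Pi(r)\longrightarrow\bigoplus_{i=1,2}\ \bigoplus_{\sigma}\Xi_{i,\sigma}(\Lambda(r))\longrightarrow0 .
\]
Each $\Xi_{i,\sigma}(\Lambda(r))$ depends only on $\Lambda(r)$, has an irreducible socle, and has five explicit constituents which are subquotients of principal series. We prove:

\begin{theorem}\label{main}
Assume that
\begin{itemize}
\item $\rho$ is absolutely irreducible;
\item $\hS[\fm_\rho]$ has nonzero locally algebraic vectors;
\item $\rho_\tp$ is semi-stable and $N^2\neq0$ on $D_{\rm st}(\rho_\tp)$.
\end{itemize}
(1) The restriction map
\[
\Hom_{\GL_3(L)}\big(\Pi(\rho_\tp),\hS[\fm_\rho]\big)\longrightarrow\Hom_{\GL_3(L)}\big(\St\otimes\Lambda(\rho_\tp),\hS[\fm_\rho]\big)
\]
is bijective, and every nonzero element of its source is an embedding.

\noindent (2) For $r$ of Steinberg type, $\Pi(r)$ embeds into $\hS[\fm_\rho]$ if and only if $r\cong\rho_\tp$.

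\noindent Hence each of the representations $\Pi(\rho_\tp)$, $\hS[\fm_\rho]^{\an}$ and $\hS[\fm_\rho]$ determines $\rho_\tp$.
\end{theorem}

The way in which the Hodge filtration is encoded can be made precise. Write $D_\sigma(r)$ for the $\sigma$-component of $D_{\dR}(r)$.

\begin{theorem}\label{ext}
Let $r$ be of Steinberg type and $\Lambda=\Lambda(r)$. For each $i$ and $\sigma$ there is an isomorphism
\begin{equation}\label{extiso}
\Ext^1_{\GL_3(L)}\big(\Xi_{i,\sigma}(\Lambda),\St\otimes\Lambda\big)\cong\wedge^{3-i}D_\sigma(r),
\end{equation}
defined up to a scalar and without reference to the Hodge filtration, with the following property. If $r=\rho_\tp$ with $\rho$ as in Theorem \ref{main}, an embedding $\St\otimes\Lambda\hookrightarrow\hS[\fm_\rho]$ extends to the extension of class $c\neq0$ if and only if $c$ spans the last nonzero step of the Hodge filtration of $\wedge^{3-i}D_\sigma(r)$.
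\end{theorem}

The model for Theorem \ref{main} is the theorem of Breuil and Ding \cite[Thm.~1.1]{BD1}. It requires $L=\Q_p$, $p\geq5$, consecutive Hodge--Tate weights, maximal level at the other places above $p$, $\overline\rho$ absolutely irreducible, and a non-splitting condition on $\overline\rho_\tp$. All of these are removed here. The non-criticality and genericity assumptions of \cite[Conj.~1.2]{BD1} are not needed either. Theorem \ref{ext} is the Steinberg case for $\GL_3(L)$ of Breuil's $\Ext^1$ conjecture \cite{Br2}, in the form recalled at the beginning of \cite{BD2}.

For $L=\Q_p$, the constituents of $\Pi(r)$ are those of the representation $\Pi(D)^-$ of \cite{BD1}, which belongs to a family introduced by Breuil \cite{Br2}. We leave out the four further constituents considered there, which carry no further parameter. Our parametrization by the Hodge filtration is geometric. We do not compare it with those of \cite{BD1} and \cite{BD2}, so we do not claim the conjectures of these papers with their normalizations.

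For general $L$, the simple $\cL$-invariants were treated by Ding \cite{Di1} and Gehrmann--Rosso \cite{GR}. We know of no earlier result of this kind on the higher ones when $L\ne\Q_p$ or when the filtration is critical. Hodge parameters of non-critical crystabelline and semi-stable representations are studied in \cite{Di2} and \cite{He}.

We now describe the proof, which uses no deformation theory of $\rho$. Let $X$ be the dual of the space of $2$-forms on the Drinfeld plane $\bH$, and take the weight to be trivial for simplicity. By $p$-adic uniformization, a map $f:X\to\hS$ is a $2$-form on a Shimura surface. If $f$ is an eigenvector for $\fm_\rho$, its de Rham class spans the Hodge line of $\rho_\tp$, or of its dual. The three coordinates of this line are obtained by composing $f$ with classes
\[
\xi_0\in\Hom(\St,X),\qquad\xi_1\in\Ext^1(v_1,X),\qquad\xi_2\in\Ext^2(1,X),
\]
where $v_1$ is a smooth generalized Steinberg representation. But a relation in $\Ext^2(1,\hS^{\an})$ need not hold in $\Ext^2(1,\hS[\fm_\rho]^{\an})$, so this says nothing yet about the eigenspace. We therefore enlarge $X$ to a representation $\tX$ in which all three classes come from embeddings $\St\hookrightarrow\tX$ (Theorem \ref{roof}). We show that $f$ extends uniquely to $\tX$, so that the extension is again an eigenvector. The Hodge line is then read off from the restrictions of $f$ to the three copies of $\St$. The Drinfeld plane and its dual give a line and a plane in $D_\sigma(\rho_\tp)$, which is the whole filtration.

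The idea of finding the filtered $(\varphi,N)$-module in the de Rham complex of $\bH$ is due to Schraen \cite{Sc}, following Dat \cite{Da}; see also \cite{BdS} and \cite{Q2}. The parabolic induction from $\GL_2$ used to build $\tX$ is taken from \cite{Br2} and \cite{BD1}. For $L=\Q_p$, Qian \cite{Q1} related Schraen's class in $\Ext^2$ to Breuil's representations.

One would like Theorem \ref{main} for $\GL_n(L)$ and all $n$. We do not prove this. For $n\geq4$ one would have to treat classes in $\Ext^k$ with $k\geq3$, and forms of top degree give only the two extreme steps of the filtration.

\medskip
\noindent\textbf{Notation.} We follow the normalizations of \cite{BD1}. In particular, if $\Lambda(r)$ has highest weight $(\lambda_1,\lambda_2,\lambda_3)$ at $\sigma$, the filtration of $D_\sigma(r)$ jumps at $-\lambda_1<1-\lambda_2<2-\lambda_3$. We write $V^\vee$ for the continuous dual of $V$, and $V_1-V_2$ for a nonsplit extension of $V_2$ by $V_1$. Extension groups, and morphisms between complexes of locally analytic representations, are computed on the duals, in the derived category of modules over the distribution algebra. Classes in $\Ext^1$ correspond to admissible extensions \cite[Lem.~2.1.1]{Br2}. Smooth extension groups are written $\Ext_\infty$. Finally $H\{\fm\}:=\bigcup_kH[\fm^k]$.

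\section{Locally analytic representations of $\PGL_3(L)$}\label{sec:loc}

In this section we construct $\tX$. We fix $\sigma:L\hookrightarrow E$, and all representations are admissible and locally $\sigma$-analytic.

\subsection{Notation and preliminaries}

We collect the standard facts that we use.

Let $G=\PGL_3(L)$, with Lie algebra $\fg$, diagonal torus $T$ and the usual simple roots $\alpha_1,\alpha_2$. Let $B$ be the lower triangular Borel subgroup, and $P_j=M_jN_j\supset B$ the parabolic subgroup whose Levi factor $M_j$ has the root $\alpha_j$. We write $\Ind_B$ and $\Ind_j$ for unnormalized locally analytic induction from $B$ and $P_j$, and add $\infty$ for smooth induction. Put $v_j=(\Ind_j^\infty1)/1$ and $\St^{\an}=\Ind_B1/(\Ind_11+\Ind_21)$.

Place $\St,v_1,1,v_2$ in this order on the corners of a square. For $\pi,\pi'$ among them, $\Ext^a_\infty(\pi,\pi')$ has dimension $1$ if $a$ is the distance from $\pi$ to $\pi'$, and is zero otherwise. Yoneda products along shortest paths are nonzero \cite{Da,Or}. The part of the Jacquet module $\pi_{N_j}$ on which the centre of $M_j$ acts trivially is
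\begin{equation}\label{jac}
1\ \text{ if }\pi=1,\qquad\St_2\ \text{ if }\pi=v_{3-j},\qquad0\ \text{ if }\pi=v_j\text{ or }\St .
\end{equation}

The next three facts hold for $G$ and for $\PGL_2(L)$; see \cite{ST2}, \cite{Koh}, \cite[\S4]{Sc} and \cite[\S2]{Di1}. In them $\pi,\pi'$ are smooth of finite length, and $P=MN_P$ is parabolic with $\fn=\mathrm{Lie}\,N_P$ of dimension $d$.
\begin{itemize}
\item[(E1)] There is a spectral sequence $\Ext^a_\infty(\pi,\pi')\otimes H^b(\fg,E)\Rightarrow\Ext^{a+b}(\pi,\pi')$. So $\Ext^a=\Ext^a_\infty$ for $a\le2$.
\item[(E2)] If the constituents of $W$ are locally algebraic or principal series, there is a spectral sequence $\Ext^a_M(H_b(N_P,V),W)\Rightarrow\Ext^{a+b}(V,\Ind_PW)$. Moreover $H_b(N_P,\pi)=\pi_{N_P}\otimes H_b(\fn,E)$.
\item[(E3)] If $W$ is locally algebraic, then $\Ext^a(\Ind_PW,\pi)\cong\Ext^{a-d}\big(\pi^\sim,\Ind_P(W^\sim\otimes\wedge^d\fn\otimes|{\wedge^d\fn}|)\big)$, where $\sim$ denotes the contragredient. In particular this group vanishes for $a<d$.
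\end{itemize}
There are no extensions between representations with distinct central characters, and we use this without comment.

For a smooth representation $\tau$ of $M_j$, put $A_j^b(\tau)=\Ind_j(\wedge^b\fn_j\otimes\tau)$. This is the space of locally analytic $b$-forms on $P_j\backslash G$ with coefficients in $\tau$, and the sequence
\[
0\to\Ind_j^\infty\tau\to A_j^0(\tau)\xrightarrow{d}A^1_j(\tau)\xrightarrow{d}A_j^2(\tau)\to0
\]
is exact. By (E2),
\begin{equation}\label{frob}
\Ext^a(\pi,A_j^b(\tau))=\Ext_{M_j}^{a-b}(\wedge^b\fn_j\otimes\pi_{N_j},\,\wedge^b\fn_j\otimes\tau).
\end{equation}
If $\tau$ is irreducible, so are $dA_j^0(\tau)$ and $A_j^2(\tau)$, and $A^1_j(\tau)$ is a nonsplit extension \cite{OSt}, \cite[\S2]{Br1}. The representation $\Ind_B1$ is multiplicity free. Its non-smooth constituents are the $dA^0_j(\tau)$ and $A_j^2(\tau)$ with $\tau\in\{1,\St_2\}$, and one irreducible principal series.

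Let $\theta=|\alpha_1|^{-1}$, and let $\tau_\theta$ be the smooth principal series of $M_2$ induced from $\theta$. It is irreducible and its central character is nontrivial. We put
\[
R=A_2^0(\tau_\theta)\subset\Ind_B\theta,\qquad C_1=dA_2^0(\St_2),\qquad\tC_2=A_1^2(1),\qquad C_3=dA_2^0(\tau_\theta).
\]
Thus $R/R^\infty=C_3$, where $R^\infty=\Ind_B^\infty\theta$ has socle $v_2$ and cosocle $v_1$. With the notation
\[
Q=v_2-1,\qquad Q_1=\St-v_1,\qquad Q_2=\St-v_2,
\]
we have $Q\subset R^\infty$ and $R^\infty/Q=Q_1$. The description of the smooth extension groups and (E1) give
\begin{equation}\label{Qvan}
\Ext^a(Q,\St)=\Ext^a(Q_1,\St)=\Ext^a(Q_2,\St)=\Ext^a(1,Q)=0\quad\text{for all }a,
\end{equation}
and the same holds for $\Ext_\infty$.

\subsection{An extension for $\PGL_2(L)$}

We construct the representation that will be induced in \S\ref{sec:ind}.

Let $I(\delta)$ be the principal series of $\PGL_2(L)$ and $\alpha$ its positive root. Then
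\[
\St_2^{\an}=I(1)/1=\St_2-I(\alpha^{-1}),\qquad I(|\alpha|^{-1})=S-I(\alpha^{-1}|\alpha|^{-1}),\quad\text{where }S=\St_2-1 .
\]

\begin{lemma}\label{gl2}
There is an extension $0\to\St_2^{\an}\to Y\to I(|\alpha|^{-1})\to0$ of representations of $\PGL_2(L)$ such that $\Hom(S,Y)=\Ext^1(S,Y)=0$.
\end{lemma}

\begin{proof}
(a) Put $I=I(|\alpha|^{-1})$ and $C=I/S$. By (E3) and (E2), $\Ext^2(C,\St_2)=\Ext^1(\St_2,I(1))=0$. The unipotent homology of $C$ consists of the characters $\alpha^{-1}|\alpha|^{-1}$ and $1$ \cite[Thm.~8.13]{Koh}, so $\Ext^2(C,I(\alpha^{-1}))=0$ by (E2). Hence every class in $\Ext^1(S,\St_2^{\an})$ extends to $I$.

Let $K=\PGL_2(\mathcal O_L)$. For $\delta$ unramified, Shapiro's lemma shows that $H^0(K,I(\delta))$ and $H^1(K,I(\delta))$ are lines. The second is spanned by the class of the deformation $I(\delta(1+\epsilon\log\alpha))$. Since $H^1(K,E)=H^2(K,E)=0$, we get $(\St_2^{\an})^K=0$, and $H^1(K,\St_2^{\an})$ is a line spanned by the restriction of a class in $\Ext^1(1,\St_2^{\an})$. Pull this class back to $S$ and extend it to $I$. This defines $Y$. The connecting map $I^K\to H^1(K,\St_2^{\an})$ is bijective. So $Y^K=0$, and $H^1(K,Y)$ injects into $H^1(K,I)$.

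(b) Let $c$ be the Casimir element. It induces a map $I\to\St_2^{\an}$. This map is zero, because $I$ has no nonzero smooth quotient by (E3) and $C$ does not occur in $\St_2^{\an}$. So $c$ kills $Y$. For any $V$ killed by $c$ there is a natural map $H^1(K,V)\to V^K$: given an extension of $E$ by $V$, apply $c$ to a lift of $1$. For $V=I$ it is injective, since $c$ acts on the above deformation by a nonzero multiple of $\epsilon$. It is therefore injective for $V=Y$, and so $H^1(K,Y)=0$.

Finally, $S$ is the cokernel of an injective Hecke operator on the compact induction of $1$ from $K$. The lemma follows.
\end{proof}

\subsection{The Drinfeld plane}\label{sec:dr}

We describe the $2$-forms on the Drinfeld plane and define the classes $\xi_k$.

Let $\bH$ be the complement of the $L$-rational lines in the projective plane $P_2\backslash\PGL_3$. Put $\Omega^\bullet=\Omega^\bullet(\bH)\otimes_{L,\sigma}E$ and $X=(\Omega^2)^\vee$. Let $J\subset U(\fg)$ be the ideal of elements which act by zero on the structure sheaf of this plane. It kills every $A_2^0(\tau)$. It also kills $X$, because $U(\fg)$ acts on forms of top degree by the transposed differential operators.

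There are four primitive ideals of $U(\mathfrak{sl}_3)$ with trivial central character: the minimal one, the maximal one, $J$, and the image of $J$ under the outer automorphism \cite{Ja}. Comparing with the annihilators of the six simple highest weight modules, one finds:
\begin{equation}\label{killed}
\text{the non-smooth constituents of $\Ind_B1$ killed by $J$ are the $dA_2^0(\tau)$ and the $A_1^2(\tau)$.}
\end{equation}

\begin{lemma}\label{X}
(1) $X$ is uniserial of the form $\St-C_1-\tC_2$, and its subrepresentation $\St-C_1$ is $A_2^0(\St_2)/v_1$.

\noindent(2) $X$ is isomorphic to the subrepresentation $\St^{\an}[J]$ of vectors killed by $J$.
\end{lemma}

\begin{proof}
Schneider and Teitelbaum show that $X$ has a filtration with successive quotients $\St,C_1,\tC_2$ \cite[\S8]{ST1} (see also \cite{OSt}). They also show that $X$ injects into the locally analytic vectors of the continuous Steinberg representation \cite[\S3]{ST1}, that is, into $\St^{\an}$ \cite{OSc}.

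(1) The image of $A_2^0(\St_2)$ in $\St^{\an}$ is $A_2^0(\St_2)/v_1$, with constituents $\St$ and $C_1$. By multiplicity one it is the second step of the filtration of $X$, and it is nonsplit by (E3).

It remains to see that $X$ has only one irreducible quotient. Choose affine coordinates $x,y$ in which $\fn_1$ acts by $\partial_x,\partial_y$. The dual of an irreducible quotient is a submodule of $\Omega^2$ containing a highest weight vector for $\mathrm{Lie}\,B$. Such a vector is killed by $\partial_x$ and $\partial_y$, so it is a multiple of $dx\wedge dy$. Hence any two such submodules meet.

(2) We have $X\subset\St^{\an}[J]$. By (\ref{killed}), the only other possible constituent of $\St^{\an}[J]$ is $A_1^2(\St_2)$. The nonsplit extension $A_1^1(\St_2)$ is a subquotient of $\Ind_B1$. So a subrepresentation of $\Ind_B1$ in which $A_1^2(\St_2)$ occurs also has the constituent $dA_1^0(\St_2)$. The latter survives in $\St^{\an}$ and is not killed by $J$.
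\end{proof}

Let $\cK$ be the dual of the complex $\Omega^\bullet$, placed in degrees $0,1,2$, and let $\iota:\cK\to\cK^0=X$ be the projection. The cohomology groups of $\cK$ are $\St,v_1,1$ \cite{SS}. By (E1) we have $\Ext^2(v_1,\St)=\Ext^2(1,v_1)=\Ext^3(1,\St)=0$. So, as in \cite{Sc}, we can choose a splitting
\begin{equation}\label{split}
\cK\cong\St\oplus v_1[-1]\oplus1[-2].
\end{equation}
It follows that $\cD:=\Hom(\cK,\St)$ has dimension $3$. Let $\xi_0:\St\hookrightarrow X$, $\xi_1\in\Ext^1(v_1,X)$ and $\xi_2\in\Ext^2(1,X)$ be the components of $\iota$.

\begin{lemma}\label{lie}
The classes $\xi_1$ and $\xi_2$ remain nonzero as extensions of $U(\fg)$-modules.
\end{lemma}

\begin{proof}
The class $\xi_k$ is the composition $\Omega^2[-2]\to\Omega^\bullet\to H^{2-k}(\Omega^\bullet)[k-2]$. For $k=2$, let $\Omega_k^\bullet\subset\Omega^\bullet$ be the subcomplex of polynomial forms in $x,y$, and $\mathfrak a_k=\langle\partial_x,\partial_y\rangle$. For $k=1$, let $\Omega_k^\bullet=(E[y]\oplus E[y]dy)\wedge dx/x$ and $\mathfrak a_k=\langle\partial_y\rangle$. In both cases $\Omega_k^\bullet[2-k]$ is the Koszul resolution of the trivial $\mathfrak a_k$-module $E$, and its invariant $2$-form represents a generator of $H^k(\mathfrak a_k,E)$. This copy of $E$ injects into $H^{2-k}(\Omega^\bullet)$, on which $\mathfrak a_k$ acts trivially. So $\xi_k$ is already nonzero over $\mathfrak a_k$.
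\end{proof}

\subsection{Parabolic induction}\label{sec:ind}

We construct an extension of $R$ by $X$ in which all of $\Ext^2(Q,X)$ dies.

By (\ref{jac}), the part of $Q_{N_2}$ with trivial central character is $1$. That of $Q_{N_1}$ is $S$, since $Q$ lies in $\Ind^\infty_1S$ and not in $\Ind^\infty_1\St_2$.

\begin{lemma}\label{dims}
(1) $\Ext^1(Q,X)=0$ and $\dim\Ext^1(Q_1,X)\le1$.

\noindent(2) $\dim\Ext^2(Q,X)\le2$.

\noindent(3) $\dim\Ext^2(Q,(\Ind_21)/1)\le1$.
\end{lemma}

\begin{proof}
By (\ref{Qvan}) we may replace $X$ by $X/\St$ in (1) and (2). For $\pi$ smooth and $a\le2$, (\ref{frob}) shows that $\Ext^a(\pi,C_1)$ injects into $\Ext^a(\pi,A_2^1(\St_2))$.

(1) By (\ref{frob}), $\Ext^1(\pi,\tC_2)=0$ and $\Ext^1(\pi,A^1_2(\St_2))=\Hom(\pi_{N_2},\St_2)$. Now use (\ref{jac}).

(2) By (\ref{frob}), $\Ext^2(Q,\tC_2)=\Hom(S,1)$ and $\Ext^2(Q,A_2^1(\St_2))=\Ext^1_{M_2}(\fn_2,\fn_2\otimes\St_2)$. Both are lines.

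(3) We have $\Ext^a(Q,\Ind_21)=H^a(M_2,E)$. For $a=2$ this is the line spanned by the cup product of the two characters $\mathrm{val}\circ\det$ and $\log\circ\det$ of $M_2\cong\GL_2(L)$. By (E1), $\Ext^3(Q,1)$ is spanned by the image of $H^3(G,E)=H^3(\fg,E)$. Its map to $H^3(M_2,E)$ is the restriction. This is injective, as the Killing form of $\mathfrak{sl}_3$ is nonzero on $\mathfrak{sl}_2$. The long exact sequence gives (3).
\end{proof}

\begin{proposition}\label{Z}
There is an extension $0\to X\to Z\to R\to0$ which does not split over $R^\infty$ and for which the map $\Ext^2(Q,X)\to\Ext^2(Q,Z)$ is zero.
\end{proposition}

\begin{proof}
(a) View $Y$ as a representation of $M_1$. We have exact sequences
\begin{gather}
0\to\Ind_1\St_2^{\an}\to\Ind_1Y\to\Ind_B\theta\to0,\label{s1}\\
0\to(\Ind_21)/1\to\Ind_1\St_2^{\an}\to\St^{\an}\to0.\label{s2}
\end{gather}
Pull (\ref{s1}) back to $R$ and push it forward to $\St^{\an}$. This gives an extension $Z_0$ of $R$ by $\St^{\an}$. Put $Z=Z_0[J]$. Then $Z\cap\St^{\an}=X$ by Lemma \ref{X}.

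We claim that $Z\to R$ is surjective. Let $\mathfrak j\subset J$ be a finite dimensional $G$-stable subspace generating $J$ as a left ideal. Since $J$ kills $R$, the map $z\mapsto(u\mapsto uz)$ embeds $Z_0/Z$ into $\mathfrak j^\vee\otimes\St^{\an}$. So every constituent of $Z_0/Z$ occurs in $\Ind_B\mu$ for some algebraic character $\mu$. The representation $C_3$ does not, because $\tau_\theta$ has a nontrivial central character \cite{OSt}, \cite[\S2]{Br1}. The cokernel of $Z\to R$ is therefore a smooth quotient of $R$, and it is zero by (E3).

(b) The character $\theta$ occurs once in the Jacquet module of $Q$ for $B$. So (E2) identifies $\Ext^1(Q,\Ind_B\theta)$ with the space of locally $\sigma$-analytic characters $\psi:T\to E$. The class of $\psi$ is the pull-back to $Q$ of $\Ind_B(\theta(1+\epsilon\psi))$. If $\psi$ is smooth, this class comes from $\Ext^1(Q,R^\infty)$. If $\psi$ is the character $\log\circ\det$ of $M_2$, it comes from $\Ext^1(Q,R)$. We obtain a $3$-dimensional subspace $\Psi\subset\Ext^1(Q,R)$ which injects into $\Ext^1(Q,\Ind_B\theta)$ and contains a plane coming from $\Ext^1(Q,R^\infty)$.

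By (E2), $\Ext^1(Q,\Ind_1Y)=\Ext^1_{M_1}(S,Y)$. This is zero by Lemma \ref{gl2} and inflation-restriction for the centre of $M_1$. So the connecting map of (\ref{s1}) is injective on $\Psi$. By (\ref{s2}) and Lemma \ref{dims}(3), the connecting map $\Psi\to\Ext^2(Q,\St^{\an})$ of $Z_0$ has a kernel of dimension at most $1$. It factors through the connecting map $\partial:\Psi\to\Ext^2(Q,X)$ of $Z$. Hence $\partial$ has rank at least $2$, and it is surjective by Lemma \ref{dims}(2). Moreover $\partial$ does not vanish on a plane, so $Z$ does not split over $R^\infty$.
\end{proof}

\subsection{The representation $\tX$}

We can now turn the three classes $\xi_k$ into embeddings of $\St$.

\begin{theorem}\label{roof}
There are a representation $\tX\supset X$ and an embedding $s:\cD^\vee\otimes\St\hookrightarrow\tX$ with the following properties.

\noindent(1) $\tX/X$ is an extension of $Q_2$ by $R/Q$.

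\noindent(2) The composition $\cK\xrightarrow{\iota}X\subset\tX$ is the tautological morphism $\cK\to\cD^\vee\otimes\St$ followed by $s$.

\noindent(3) The cokernel $\Xi$ of $s$ has constituents $C_1,\tC_2,v_1,C_3,v_2$ and socle $C_1$.

\noindent(4) The connecting map $\cD=\Hom(\cD^\vee\otimes\St,\St)\to\Ext^1(\Xi,\St)$ is bijective.
\end{theorem}

\begin{proof}
Write $[Q],[Q_1],[Q_2]$ for the classes of the three smooth extensions. Through (\ref{split}), the classes $e_0=\mathrm{id}$, $e_1=[Q_1]$ and $e_2=[Q_2]\circ[Q]$ form a basis of $\cD$. For (2) we need linearly independent maps $s_k:\St\to\tX$ with $\xi_k=s_k\circ e_k$. We take $s_0=\xi_0$.

(a) By Lemma \ref{dims}(1), $Q\subset R$ lifts to $Z$. The quotient $Z_1=Z/Q$ is an extension of $R/Q$ by $X$. Let $\gamma\in\Ext^1(Q_1,X)$ be its restriction to $Q_1\subset R/Q$. Then $\gamma\neq0$, since $Z$ does not split over $R^\infty$. By Lemma \ref{dims}(1), $\gamma$ spans $\Ext^1(Q_1,X)$, so this group dies in $Z_1$. In particular the pull-back of $\xi_1$ to $Q_1$ dies in $Z_1$. This means that $\xi_1=s_1\circ[Q_1]$ in $\Ext^1(v_1,Z_1)$ for some $s_1:\St\to Z_1$.

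Suppose that $s_1$ is a multiple of $s_0$. As $\Hom(v_1,R/Q)=0$, the equality $\xi_1=s_1\circ[Q_1]$ then holds in $\Ext^1(v_1,X)$. But $Q_1$ splits over $U(\fg)$, which contradicts Lemma \ref{lie}. So $s_0$ and $s_1$ span a subrepresentation $\St^{\oplus2}\subset Z_1$.

(b) By Proposition \ref{Z}, the pull-back of $\xi_2$ to $Q$ dies in $Z_1$. So $\xi_2=\eta\circ[Q]$ in $\Ext^2(1,Z_1)$ for some $\eta\in\Ext^1(v_2,Z_1)$. Let $\tX$ be the extension of $v_2$ by $Z_1\oplus\St$ of class $(\eta,-[Q_2])$, and let $s_2$ be the inclusion of the second summand. In $\tX$ we have $\eta=s_2\circ[Q_2]$, hence $\xi_2=s_2\circ e_2$. This proves (1) and (2).

(c) The representation $\Xi$ is obtained from $X/\St=C_1-\tC_2$ by three successive extensions, with quotients $v_1$, $C_3$ and $v_2$. For (3) we show that none of them splits.

The first pulls back to the image of $\gamma$ in $\Ext^1(Q_1,X/\St)$, which is nonzero by (\ref{Qvan}). If the second were split, $v_1$ would be a quotient of $R$, contrary to (E3). Suppose that the third is split. Then $\eta$ comes from $\Ext^1(v_2,\St^{\oplus2})$, so $\xi_2=(as_0+bs_1)\circ e_2$ in $\Ext^2(1,Z_1)$ for some $a,b\in E$. We can write $e_2=[Q_1]\circ\beta$ with $\beta\in\Ext^1_\infty(1,v_1)$, and then
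\[
\xi_2=(a\,\xi_0\circ[Q_1]+b\,\xi_1)\circ\beta\quad\text{in }\Ext^2(1,Z_1).
\]
Now $\Ext^1(1,R/Q)=0$ by (\ref{frob}) and (\ref{Qvan}), so this equality holds in $\Ext^2(1,X)$. As $\beta$ splits over $U(\fg)$, it contradicts Lemma \ref{lie}.

(d) For (4) it suffices to show that $\Ext^a(\tX,\St)=0$ for $a=0,1$. The representation $\tX$ is filtered by $A_2^0(\St_2)/v_1$, $A_1^2(1)$, $R/Q$ and $Q_2$. For each of these the vanishing follows from (E3), (\ref{Qvan}) and $\Hom(v_1,\St)=0$.
\end{proof}

We fix $(\tX,s)$ once and for all. From now on the objects $X,\tX,\Xi,\cD$ carry the index $(1,\sigma)$. The index $(2,\sigma)$ refers to their images under the outer automorphism of $G$, that is, to the dual Drinfeld plane.

\section{$\cL$-invariants for $\GL_3(L)$}

In this section we put a Frobenius grading and a monodromy operator on $\cD$, and use them to define $\Pi(r)$.

\subsection{Frobenius and monodromy}

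We show that $\cD$ has a structure which is compatible with all the quotients of $\bH$ at once.

A \emph{graded $N$-space} is a finite dimensional vector space with a $\Q$-grading and an endomorphism $N$ of degree $-1$. Two graded $N$-spaces of dimension $3$ with $N^2\ne0$ are isomorphic up to a shift of the grading, and the isomorphism is unique up to a scalar. If $r$ is de Rham, the slopes of Frobenius and the monodromy on $D_{\rm pst}(r)$ make $D_\sigma(r)$ a graded $N$-space. Twisting $r$ by a de Rham character only shifts the grading and the Hodge filtration.

We use Hyodo--Kato cohomology in the following form \cite{CN1,CN2} (see also \cite{BGV}), and we normalize $B_{\rm st}\subset B_{\dR}$ as in these papers. There is an \'etale sheaf $R\Gamma_{\HK}$ of dg-algebras over $\Q_p^{\rm nr}$ on smooth dagger varieties over $\mathbb C_p$, with operators $\varphi$ and $N$. There is a multiplicative and Galois equivariant isomorphism $R\Gamma_{\HK}\widehat\otimes\,\mathbb C_p\cong R\Gamma_{\dR}$, natural in the $\infty$-categorical sense. For quasi-compact varieties the cohomology groups are finite dimensional. For a smooth projective variety over a $p$-adic field, $H^a_{\HK}\cong D_{\rm pst}(H^a_{\text{\'et}})$, compatibly with $\varphi$, $N$ and the Hodge filtration.

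Let $\Gamma\subset G$ be discrete and cocompact, and $W$ a finite dimensional $E[\Gamma]$-module. The space $H^2(\Gamma,\Omega^\bullet\otimes W)$ is the $\sigma$-component of $H^2(\Gamma,R\Gamma_{\dR}(\bH)\otimes_{\Q_p}W)$. By the above and Galois descent it is a graded $N$-space. An element $g\in\Hom_\Gamma(\St,W)=H^0(\Gamma,\St^\vee\otimes W)$ and a morphism $e:\St^\vee\to\Omega^\bullet[2]$ in $\cD$ give a class $g\circ e\in H^2(\Gamma,\Omega^\bullet\otimes W)$.

\begin{proposition}\label{HK}
The space $\cD$ has a structure of graded $N$-space, with $N^2\ne0$, such that $e\mapsto g\circ e$ is a morphism of graded $N$-spaces for all $\Gamma$, $W$ and $g$.
\end{proposition}

\begin{proof}
(a) Let $?\in\{\dR,\HK\}$. Cover $\bH$ by the dagger affinoids lying over the closed chambers of the building, and let $U$ run through their finite intersections. For a compact open subset $\Sigma\subset G^m$, put
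\[
\mathcal F_?(\Sigma,U)=\varinjlim_{\mathcal B}R\Gamma_?(\mathcal B\times U)\otimes_{\Q_p}\St ,
\]
where $\mathcal B$ runs through the shrinking neighbourhoods of $\Sigma$ in $\PGL_3^m$ which are finite disjoint unions of closed polydiscs. Take the product over a partition of $G^m$ into compact open sets, and then the \v Cech complex in $U$. A small polydisc around $h\in G$ carries $U$ into $hU$, and $\St$ is smooth. So the action of $G$ makes these complexes a cosimplicial object in $m$. Let $\cD_?$ be the $H^2$ of its totalization.

Polydiscs are acyclic, so $\mathcal F_?(\Sigma,U)\simeq R\Gamma_?(U)\otimes C^\infty(\Sigma,\St)$. Filtering by $m$, we therefore get a spectral sequence whose $E_1$-page is the complex of locally constant cochains. Its term $E_2^{ab}$ is, up to extension of scalars, $\Ext^a_\infty(H^b(\Omega^\bullet)^\vee,\St)$. This is a line when $a+b=2$, and zero otherwise. Hence $\cD_{\dR}$, formed over $L$, is free of rank $3$ over $L\otimes E$, and $\cD_{\HK}\otimes\mathbb C_p\cong\cD_{\dR}\otimes_L\mathbb C_p$. By Galois descent, the $\sigma$-component $\cD'$ of $\cD_{\dR}$ is a graded $N$-space.

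Given $(\Gamma,W,g)$, restrict to the points of $\Gamma^m\subset G^m$ and apply $g$. This is compatible with both theories, so it defines a morphism of graded $N$-spaces
\[
\mathrm{ev}_g:\cD'\longrightarrow H^2(\Gamma,\Omega^\bullet\otimes W).
\]

(b) For $?=\dR$, replace the forms on $\mathcal B\times U$ by the forms relative to $\mathcal B$. This maps our complex to the complex of locally analytic cochains of $G$ with values in $\prod_U\Omega^\bullet(U)\otimes\St$. By integration, such a cocycle is a map of complexes of modules over the distribution algebra. Its source is the bar resolution $C^{\an}(G^{\bullet+1},\St)^\vee$ of $\St^\vee$, and its target is the \v Cech resolution of $\Omega^\bullet[2]$. We obtain a linear map $u:\cD'\to\cD$. Restricting to Dirac distributions on $\Gamma$ shows that $\mathrm{ev}_g(e)=g\circ u(e)$.

(c) Take $W=E$ and $\Gamma$ torsion free of large covolume. Then $C^\infty(\Gamma\backslash G,E)$ is semi-simple and contains $\St$; let $g$ correspond to an embedding. For smooth $\pi$ we have $H^a(\Gamma,\pi^\vee)=\Ext^a_\infty(\pi,C^\infty(\Gamma\backslash G,E))$ \cite[\S5]{SS}. So $\mathrm{ev}_g$ is injective on $E_2$-terms. Both spectral sequences degenerate, the second by (\ref{split}), and hence $\mathrm{ev}_g$ is injective. By (b), $u$ is injective, and it is bijective as both spaces have dimension $3$. We transport the structure of $\cD'$ to $\cD$.

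The quotient $E_2^{02}$ of $\cD'$ has slope $2$. By the monodromy-weight theorem for $\Gamma\backslash\bH$ \cite{dS}, $N^2$ is injective on the part of slope $2$ of $H^2(\Gamma,\Omega^\bullet)$. So $N^2\ne0$ on $\cD$.
\end{proof}

\subsection{The representation $\Pi(r)$}\label{sec:Pi}

We define $\Pi(r)$ and the isomorphism (\ref{extiso}).

Let $r$ be of Steinberg type and $\Lambda=\Lambda(r)$. Let $V$ be an admissible locally $\Q_p$-analytic representation of $\GL_3(L)$ with trivial generalized infinitesimal character. We write $V(\Lambda)$ for the direct summand of $V\otimes\Lambda$ with the generalized infinitesimal character of $\Lambda$. This translation functor is an equivalence of categories \cite{JLS}, and $\St(\Lambda)=\St\otimes\Lambda$.

By Proposition \ref{HK} there is an isomorphism of graded $N$-spaces (up to a shift)
\begin{equation}\label{DD}
\cD_{i,\sigma}\cong\wedge^{3-i}D_\sigma(r),
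\end{equation}
unique up to a scalar. Let $\ell_{i,\sigma}(r)\subset\cD_{i,\sigma}$ be the line corresponding to the last nonzero step of the Hodge filtration. For any line $\ell\subset\cD_{i,\sigma}$, put
\[
\Pi_{i,\sigma}(\ell)=\big(\tX_{i,\sigma}/s(\ell^\perp\otimes\St)\big)(\Lambda).
\]
This is an extension of $\Xi_{i,\sigma}(\Lambda)$ by $\St\otimes\Lambda$. \emph{We define $\Pi(r)$ as the amalgamated sum over $\St\otimes\Lambda$ of the $\Pi_{i,\sigma}(\ell_{i,\sigma}(r))$, for all $i$ and $\sigma$.} It is multiplicity free.

Consider a locally $\Q_p$-analytic extension of $\Xi_{i,\sigma}$ by $\St$. The centre of $\GL_3(L)$ acts trivially on it, because $\Hom(\Xi_{i,\sigma},\St)=0$. The copies of $\mathfrak{sl}_3$ at the embeddings other than $\sigma$ act through an abelian Lie algebra, hence trivially. So Theorem \ref{roof}(4) gives
\[
\Ext^1_{\GL_3(L)}(\Xi_{i,\sigma}(\Lambda),\St\otimes\Lambda)\cong\cD_{i,\sigma},
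\]
and the extension attached to a generator of $\ell$ is $\Pi_{i,\sigma}(\ell)$. Composing with (\ref{DD}) defines (\ref{extiso}).

\begin{lemma}\label{det}
The representation $r$ is determined by $\Lambda(r)$ and the lines $\ell_{i,\sigma}(r)$.
\end{lemma}

\begin{proof}
From $\Lambda(r)$ we recover the Hodge--Tate weights and the Weil--Deligne representation, hence the $(\varphi,N)$-module $D_{\rm st}(r)$, and hence the isomorphisms (\ref{DD}). The lines $\ell_{2,\sigma}(r)$ and $\ell_{1,\sigma}(r)$ then give the steps of dimension $1$ and $2$ of the filtration of $D_\sigma(r)$.
\end{proof}

\section{Local-global compatibility}

In this section we prove Theorems \ref{main} and \ref{ext}. We fix $\rho$ as in Theorem \ref{main} and put $\fm=\fm_\rho$.

\subsection{Global setup}

We express maps to $\hS$ through the cohomology of lattices in $G$.

By base change \cite{Ro} and classical local-global compatibility \cite{Ca}, $\rho_\tp$ is of Steinberg type, and the locally algebraic vectors of $\hS[\fm]$ are
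\[
\cM\otimes\St\otimes\Lambda,\qquad\text{where }\Lambda=\Lambda(\rho_\tp),\quad\cM=\Hom_{\GL_3(L)}(\St\otimes\Lambda,\hS[\fm])\ne0 .
\]
Let $h_1,\dots,h_t$ represent $\bU(F^+)\backslash\bU(\mathbb A^{\infty,\wp})/U^\wp$, and let $\Gamma_j$ be the image in $G$ of $\bU(F^+)\cap h_jU^\wp h_j^{-1}$. It is discrete and cocompact. It acts on $W=W^\wp\otimes\Lambda^\vee$, since central elements act by scalars, which are trivial because $\cM\ne0$. For an $E[G]$-module or complex $M$, put
\[
\HH^a(M)=\bigoplus_jH^a(\Gamma_j,M\otimes W).
\]
The Hecke algebra acts on these spaces, functorially in $M$. For a locally analytic representation $V$ of $G$ we have $\HH^0(V^\vee)=\Hom_{\GL_3(L)}(V\otimes\Lambda,\hS)$. When $V(\Lambda)$ is defined, $\Hom_{\GL_3(L)}(V(\Lambda),\hS)$ is a direct summand of this space, functorially in $V$.

For $\pi$ smooth of finite length, $\HH^a(\pi^\vee)=\Ext^a_\infty(\pi,\bigoplus_jC^\infty(\Gamma_j\backslash G,W))$. The second argument is a space of classical automorphic forms, so it is semi-simple for $G$ and for the Hecke algebra. Hence $\HH^a(\pi^\vee)$ is finite dimensional, and
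\begin{equation}\label{sm}
\HH^a(\pi^\vee)\{\fm\}=\Ext^a_\infty(\pi,\St)\otimes\cM .
\end{equation}
In \S\S\ref{sec:ps} and \ref{sec:unif} we fix $\sigma$, take $i=1$ and drop the indices. The case $i=2$ is symmetric.

\subsection{Principal series}\label{sec:ps}

We show that eigenvectors extend uniquely from $X$ to $\tX$.

Call a representation $V$ \emph{negligible} if all the $\HH^a(V^\vee)$ are finite dimensional and $\HH^a(V^\vee)\{\fm\}=0$. If two terms of a short exact sequence are negligible, so is the third.

\begin{lemma}\label{ps}
For every $\sigma$-algebraic character $\mu$ of $T$, the representation $V=\Ind_B(\mu\theta)$ is negligible.
\end{lemma}

\begin{proof}
Kohlhaase and Schraen resolve $V$ by the Koszul complex of two Hecke operators acting on a compact induction from an Iwahori subgroup \cite[\S2]{KS}. As a result $\HH^\bullet(V^\vee)$ is computed by the Koszul complex of two commuting operators $u_1-1,u_2-1$ on a Banach space of overconvergent forms, with $u_1u_2$ compact \cite{KS}, \cite{GR}. By Riesz theory we may replace this space by a finite dimensional one, on which the $u_k-1$ are nilpotent. So the cohomology is finite dimensional, and if $\fm$ is in the support of some $\HH^a(V^\vee)$, then it is in that of $\HH^0(V^\vee)$. Assume this. There is then a nonzero map $f:V\otimes\Lambda\to\hS[\fm]$.

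Let $B^+=TN^+$ be the upper Borel subgroup. The locally polynomial functions with compact support in the big cell generate a dense subrepresentation of $V$. So $f$ is nonzero on $\mathcal P\otimes C_c^\infty(N^+,\theta)$, where $\mathcal P$ is the tensor product of a dual Verma module with $\Lambda$. Divide $\mathcal P$ by the largest submodule on which $f$ vanishes, and take a highest weight vector of the quotient. This produces a locally algebraic character in Emerton's Jacquet module $J_{B^+}(\hS[\fm]^{\an})$. Its smooth part is $\theta$ times that of $J_{B^+}(\St\otimes\Lambda)$.

Each of these two characters defines a point of the eigenvariety above $\rho$. Since $\rho$ is absolutely irreducible, global triangulation \cite[Thm.~6.3.13]{KPX} applies at both points, as in \cite[Prop.~6.3.4]{Br2} and \cite[\S4]{Di1}. It says that each character is, up to a fixed twist and an algebraic character, the parameter of a triangulation of $D_{\rm rig}(\rho_\tp)$. As $N^2\ne0$, there is only one triangulation. So $\theta=1$, a contradiction.
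\end{proof}

\begin{proposition}\label{extend}
The restriction map $\Hom(\tX(\Lambda),\hS)\{\fm\}\to\Hom(X(\Lambda),\hS)\{\fm\}$ is bijective. Moreover $\Hom(\tC_2(\Lambda),\hS[\fm])=0$.
\end{proposition}

\begin{proof}
The representation $R$ is the kernel of a surjection $\Ind_B\theta\to\Ind_B(\alpha_2^{-1}\theta)$, so it is negligible by Lemma \ref{ps}. So are $Q$ and $Q_2$, by (\ref{sm}) and (\ref{Qvan}). Hence $\tX/X$ is negligible by Theorem \ref{roof}(1). The space $\HH^0(X^\vee)$ consists of sections of vector bundles on the proper quotients $\Gamma_j\backslash\bH$, so it is finite dimensional. The first statement now follows from the long exact sequence.

The representation $\tC_2$ is a quotient of $A_1^2(S)$. The latter is the kernel of a surjection $\Ind_B(\mu\theta)\to\Ind_B(\alpha_1^{-1}\mu\theta)$ with $\mu=\wedge^2\fn_1$, so it is negligible. This gives the second statement.
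\end{proof}

\subsection{Uniformization}\label{sec:unif}

We identify the de Rham classes of eigenforms with the Hodge line.

By (\ref{split}) and (\ref{sm}), we have $\HH^a(\Omega^\bullet)\{\fm\}=0$ for $a\ne2$, and $e\otimes g\mapsto g\circ e$ is an isomorphism
\begin{equation}\label{H2}
\cD\otimes\cM\xrightarrow{\ \sim\ }\HH^2(\Omega^\bullet)\{\fm\}.
\end{equation}

\begin{proposition}\label{unif}
The map $\Hom(X(\Lambda),\hS)\{\fm\}\to\cD\otimes\cM$, $f\mapsto f\circ\iota$, is injective, and its image is $\ell(\rho_\tp)\otimes\cM$.
\end{proposition}

\begin{proof}
(a) Let $(\lambda_1,\lambda_2,\lambda_3)$ be the highest weight of $\Lambda$ at $\sigma$. The stabilizer of a point of $\bH$ in $\PGL_3$ is parabolic, and it filters the $\sigma$-factor of $W$ according to the weights of the centre of its Levi quotient. This makes $\Omega^\bullet\otimes W$ a filtered de Rham complex, with jumps in an interval of length $\lambda_1-\lambda_3+2$. Its last step lies in degree $2$. It consists of the $2$-forms with values in the invariants of the unipotent radical. By the translation principle, this is the only graded piece of $\Omega^2\otimes\Lambda^\vee$ having the infinitesimal character of $\Lambda^\vee$. So the last step is $X(\Lambda)^\vee\otimes W^\wp[-2]$, and the map in the statement is induced by its inclusion.

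We may enlarge $E$ and shrink $U^\wp$. Let $\pi$ be an automorphic representation of $\bU$ which contributes to $\cM$. It has multiplicity one \cite{Ro}. By (\ref{H2}), the $\pi^{\infty,\wp}$-isotypic part of $\varinjlim_{U^\wp}\HH^2(\Omega^\bullet)$ is $\cD\otimes\pi^{\infty,\wp}$. Its filtration is stable under $\bU(\mathbb A^{\infty,\wp})$, so it comes from a filtration $\Fil_\pi$ of $\cD$. We prove below that
\begin{itemize}
\item[(i)] the Hodge spectral sequence for $\HH^\bullet(\Omega^\bullet)$ degenerates;
\item[(ii)] the isomorphism (\ref{DD}) for $r=\rho_\tp$ carries $\Fil_\pi$ to the Hodge filtration, up to a shift.
\end{itemize}
By (i), our map is injective with image the last step of the filtration. The extreme jumps of $\wedge^{3-i}D_\sigma(\rho_\tp)$ differ by exactly $\lambda_1-\lambda_3+2$. So by (ii) this last step is $\ell(\rho_\tp)$ for every $\pi$, and the proposition follows.

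(b) Let $I$ be the group of unitary similitudes of $\bU$ with rational multiplier. Since $3$ is odd, $I$ is the product of $\bU$ and of its centre, on rational as well as on adelic points. Extend the algebraic part of $W$ to a representation $\xi$ of $I$. Extending central characters, we see that $\pi$ extends to an automorphic representation $\widetilde\pi$ of $I$ of multiplicity one. In the same way $\HH^\bullet(M)$ is a direct summand of its analogue for $I$, functorially in $M$. So we may work with $I$.

Again because $3$ is odd, $I$ has an inner form $I'$ which differs from it at exactly two places of $F^+$. At one real place it has signature $(1,2)$, and at $\wp$ it is given by a division algebra of invariant $1/3$. Let $\mathrm{Sh}$ be its Shimura variety, for a CM type adapted to the places above $p$, with maximal level at $\wp$. This is a projective surface of PEL type; let $\mathcal A$ be its universal abelian scheme. By the uniformization theorem \cite[Thm.~6.50]{RZ} (see also \cite{Va}),
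\[
\mathrm{Sh}_{\mathbb C_p}^{\an}\cong I(\Q)\backslash\big(\bH_{\mathbb C_p}\times I'(\mathbb A^\infty)/U\big),
\]
compatibly with the Hecke operators, where $U$ is the level. The pull-back to $\bH$ of $H^1_{\dR}(\mathcal A/\mathrm{Sh})$ is a constant connection, filtered by the period map $\bH\subset\mathbb P^2$ \cite[Prop.~5.15]{RZ}. Exchanging $\tp$ and its conjugate exchanges the two Drinfeld planes, so both are obtained.

The cohomology of $\mathrm{Sh}$ with coefficients in $\xi$ is cut out from that of a power $\mathcal A^m$ by an idempotent made of endomorphisms, up to a Tate twist \cite[\S III.2]{HT}. Hence our filtered complex computes a direct summand of the de Rham cohomology of the smooth projective variety $\mathcal A^m$. (The unramified part of $\Lambda$ selects an eigenspace for the Hecke action at $\wp$.) This proves (i).

(c) We check that this identification respects the gradings, up to a shift, and $N$. Let $\mathcal A_\bH$ be the pull-back of $\mathcal A$ to one copy of $\bH$. Consider the summand of $R\Gamma_{\HK}(\mathcal A_\bH)$ on which multiplication by $2$ on $\mathcal A$ acts by $2$. Its lowest cohomology group, in degree $1$, is a $(\varphi,N)$-module $H$, and $H\otimes\mathbb C_p$ is the space of horizontal sections of the above connection. The cup product gives a map
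\[
R\Gamma_{\HK}(\bH)\otimes H^{\otimes m}[-m]\longrightarrow R\Gamma_{\HK}(\mathcal A_\bH^m),
\]
which commutes with $\varphi$, $N$, the arithmetic group and the endomorphisms of $\mathcal A$. On the de Rham side it is the identification used in (b). The idempotent cuts out from $H^{\otimes m}\otimes E$ the tensor product of $\xi$ with a $(\varphi,N)$-module of rank one. The slope of the latter is the same for all copies of $\bH$, as the special fibres of $\mathcal A$ form a single isogeny class. We conclude by descent from $\bH$ to $\mathrm{Sh}$.

Let $\mathcal R^a$ be the Galois representation on the multiplicity space of $\widetilde\pi$ in $H^a_{\text{\'et}}(\mathrm{Sh},\xi)$. By (\ref{H2}) and the line preceding it, $\mathcal R^a=0$ for $a\neq2$ and $\dim\mathcal R^2=3$. By Proposition \ref{HK} and the comparison theorem for $\mathcal A^m$,
\begin{equation}\label{comp}
(\cD,\Fil_\pi)\cong D_\sigma(\mathcal R^2)
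\end{equation}
as filtered graded $N$-spaces, up to shifts.

(d) Kottwitz \cite[Thm.~1]{Kot} computes the trace of almost every Frobenius element on $\sum_a(-1)^a\mathcal R^a$. Up to a fixed integer and a Tate twist, it is the trace of the Satake parameter of $\widetilde\pi$ in the representation of the dual group attached to the Hodge cocharacter. This representation is a twist of the standard one or of its exterior square, according to which of the two projective planes is the flag variety of that cocharacter. With our normalizations it is $\wedge^{3-i}$, as one sees on the Hodge numbers: for the plane of index $i$, the last two jumps differ by $\lambda_i-\lambda_{i+1}+1$.

By Chebotarev's theorem, applied to primes of degree one, the semi-simplification of $\mathcal R^2$ is thus a twist of $\wedge^{3-i}\rho$ by a character. The restriction of $\rho$ to the reflex field is semi-simple, and it is indecomposable because $N^2\ne0$. So it is irreducible, and $\mathcal R^2$ itself is a twist of $\wedge^{3-i}\rho$. The twisting character is de Rham at our place, since both representations are. Now (\ref{comp}) and the uniqueness of (\ref{DD}) give (ii).
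\end{proof}

\subsection{Proof of the main results}

We put the preceding results together.

\begin{proposition}\label{key}
For each $i$ and $\sigma$, composition with $s$ is an isomorphism
\[
\Hom_{\GL_3(L)}\big(\tX_{i,\sigma}(\Lambda),\hS[\fm]\big)\xrightarrow{\ \sim\ }\ell_{i,\sigma}(\rho_\tp)\otimes\cM\ \subset\ \cD_{i,\sigma}\otimes\cM .
\]
\end{proposition}

\begin{proof}
By (\ref{sm}), $\Hom(\cD^\vee\otimes\St\otimes\Lambda,\hS)\{\fm\}=\cD\otimes\cM$. Let $f\in\Hom(\tX(\Lambda),\hS)\{\fm\}$. By Theorem \ref{roof}(2), the element $f\circ s$ of $\cD\otimes\cM$ corresponds under (\ref{H2}) to $f|_{X(\Lambda)}\circ\iota$. So by Propositions \ref{extend} and \ref{unif}, $f\mapsto f\circ s$ is an isomorphism from $\Hom(\tX(\Lambda),\hS)\{\fm\}$ onto $\ell(\rho_\tp)\otimes\cM$. It is Hecke equivariant and $\fm$ kills its target. Hence $\fm$ kills its source.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
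A map $f$ on $\tX_{i,\sigma}(\Lambda)$ factors through $\Pi_{i,\sigma}(\ell)$ if and only if $f\circ s\in\ell\otimes\cM$. So Proposition \ref{key} shows that restriction to $\St\otimes\Lambda$ gives
\begin{equation}\label{final}
\Hom_{\GL_3(L)}\big(\Pi_{i,\sigma}(\ell),\hS[\fm]\big)\cong
\begin{cases}\cM&\text{if }\ell=\ell_{i,\sigma}(\rho_\tp),\\0&\text{otherwise.}\end{cases}
\end{equation}
In view of the definition of (\ref{extiso}) in \S\ref{sec:Pi}, this is the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Bijectivity follows from (\ref{final}) and the definition of $\Pi(\rho_\tp)$ as an amalgamated sum. Let $f:\Pi(\rho_\tp)\to\hS[\fm]$ be nonzero. It is injective on $\St\otimes\Lambda$, so its kernel embeds into $\bigoplus\Xi_{i,\sigma}(\Lambda)$. Suppose that the kernel is nonzero. By Theorem \ref{roof}(3) it contains the constituent $C_1(\Lambda)$ for some index $(i,\sigma)$. By multiplicity one, this constituent does not occur in the image of $f$.

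By Lemma \ref{X}(1), the map $X_{i,\sigma}(\Lambda)\to\hS[\fm]$ induced by $f$ then factors through $\tC_2(\Lambda)$. By Proposition \ref{extend} it is zero, and so is the map induced on $\tX_{i,\sigma}(\Lambda)$. But the image of $\tX_{i,\sigma}(\Lambda)$ in $\Pi(\rho_\tp)$ contains $\St\otimes\Lambda$, a contradiction.

(2) One implication follows from (1), as $\cM\neq0$. Conversely, suppose that $\Pi(r)$ embeds into $\hS[\fm]$. The locally algebraic vectors give $\Lambda(r)\cong\Lambda$. Then (\ref{final}) gives $\ell_{i,\sigma}(r)=\ell_{i,\sigma}(\rho_\tp)$ for all $i$ and $\sigma$, and $r\cong\rho_\tp$ by Lemma \ref{det}.
\end{proof}

\end{document}
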